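\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Bethe}{Bethe}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\range}{range}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{A Deterministic Approximation Scheme for\\ Permanents of Small Stable Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
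\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates the permanent of any
nonnegative $n\times n$ matrix within a factor $1+\eps$. Its running time is
$(en/r)^{O(r)}$ times a polynomial in the input length and $1/\eps$, where $r$
is the stable rank of the doubly stochastic scaling of the matrix. A
$d$-regular bipartite graph has $r=n/d$. Counting perfect matchings therefore
has a deterministic fully polynomial-time approximation scheme on all regular
bipartite graphs of linear degree, with no expansion assumption.

The proof rests on an inequality for complex matrices. If $M$ has operator norm
at most one and $r=\max\{1,\norm M_F^2\}$, then
$|\per(M)|\le e^{-n}(en/r)^{O(r)}$. This is sharp up to the constant in the
exponent. We do not obtain a polynomial-time scheme for all nonnegative
matrices.
\end{abstract}

\section{Introduction}

For an $n\times n$ matrix $A$, let
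\[
  \per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^nA_{i,\sigma(i)}.
\]
When $A$ is a $0/1$ matrix, this counts the perfect matchings of a bipartite
graph. Exact evaluation is $\#\mathrm P$-hard \cite{Valiant}, but with
randomness a relative error $\eps$ can be reached in polynomial time for every
nonnegative matrix \cite{JSV}. Whether there is a deterministic fully
polynomial-time approximation scheme (FPTAS) is open.

Deterministic algorithms have advanced in two directions. One accepts a large
error on all inputs. Matrix scaling gives a factor $e^n$ \cite{LSW}, and the
Bethe permanent gives $2^{n/2}$ \cite{AR}. Anari \cite{Anari} and Narang and
Perkins \cite{NP} lowered the base below $\sqrt2$. Dong and Jain then reached
$(1+\eps)^n$ \cite{DJ}, and Kudria, Luo, and Majid reached
$\exp(O(n(\log\log n)^2/\log n))$ \cite{KLM}. The other direction asks for error
$1+\eps$ on restricted inputs. Here Yi gave an FPTAS for graphs of minimum degree
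at least $(1/2+\gamma)n$ \cite{Yi}. Such graphs are automatically well connected.
Below density $1/2$, even a regular graph can consist of several nearly
disconnected pieces.

We give an algorithm that achieves error $1+\eps$ on every input, with a running
time governed by one parameter. Suppose $A\ge0$ and $\per(A)>0$. The
\emph{doubly stochastic scaling} of $A$ is the unique minimizer $P$ of
$\sum_{i,j}X_{ij}\log(X_{ij}/A_{ij})$ over doubly stochastic matrices $X$
supported on the positive entries of $A$. Put
\[
  r(A)=\sum_{i,j}P_{ij}^2\in[1,n].
\]
Since $P$ has operator norm one, $r(A)$ is the \emph{stable rank} of $P$.

\begin{theorem}[Main theorem]\label{thm:main}
There is a deterministic algorithm that, given $A\in\Q_{\ge0}^{n\times n}$ of bit
length $B$ with $\per(A)>0$ and a rational $0<\eps\le1$, returns a number $L$
satisfying
\[
  L\le\per(A)\le(1+\eps)L
\]
in time $(en/r)^{O(r)}\poly(B,1/\eps)$, where $r=r(A)$. The implied constants are
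absolute.
\end{theorem}

For a $d$-regular bipartite graph we have $P=A/d$ and $r=n/d$.

\begin{corollary}[Regular graphs]
The number of perfect matchings of any $d$-regular bipartite graph with $n$
vertices on each side can be approximated within $1+\eps$ in deterministic time
$(ed)^{O(n/d)}\poly(n,1/\eps)$.
\end{corollary}

This is an FPTAS whenever $d\ge\delta n$ for a fixed $\delta>0$. The time is
quasipolynomial for $d\ge n/\poly(\log n)$, and it is $\exp(O(n^{1-c}\log n))$
for $d\ge n^c$.

The parameter is also controlled by the Bethe permanent. Evaluating the Bethe
objective of $P$ at $P$ itself, and using $(1-x)\log(1-x)\ge-x+x^2/2$, gives
\[
  \Bethe(P)\ge\prod_{i,j}(1-P_{ij})^{1-P_{ij}}\ge e^{-n+r/2}.
\]
So \cref{thm:main} is an FPTAS on every class of matrices for which the Bethe
lower bound improves on the scaling lower bound $e^{-n}$ by at most a constant
factor.

The main theorem follows from a statement that does not use nonnegativity.

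\begin{theorem}[Complex contractions]\label{thm:complex}
Let $M\in\C^{n\times n}$ have operator norm at most one, and put
$r=\max\{1,\norm M_F^2\}$. Then
\begin{equation}\label{eq:inequality}
  |\per(M)|\le e^{-n}(en/r)^{Cr}
\end{equation}
for an absolute constant $C$. If $M$ has Gaussian rational entries and bit length
$B$, then for rational $0<\eps\le1$ a deterministic algorithm computes $\per(M)$
to additive error $\eps e^{-n}$ in time $(en/r)^{O(r)}\poly(B,1/\eps)$.
\end{theorem}

Inequality \eqref{eq:inequality} is sharp up to the value of $C$. A block
diagonal matrix with $r=n/d$ blocks of order $d$, each with all entries $1/d$,
has permanent $(d!/d^d)^r\ge e^{-n}(2\pi n/r)^{r/2}$. We have not tried to keep
the constants small.

\paragraph*{What is not proved.}
The result falls short of an FPTAS for all nonnegative matrices. Graphs of
bounded degree have $r=\Theta(n)$, and on them our algorithm takes exponential
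time. In particular, we do not improve the worst-case polynomial-time factor of
\cite{KLM}.

\subsection{Proof overview}

After scaling, the van der Waerden inequality says that the permanent is at least
about $e^{-n}$. Hence additive error $\eps e^{-n}$ suffices. The known general
additive estimates work at scale $1$, so we must gain the whole factor $e^{-n}$.
We do this in three steps.

\paragraph*{Remove the large singular values exactly.}
Only $O(r)$ singular values of $M$ exceed a fixed small threshold. Let $H$ be the
matrix left after removing them. We write $\per(M)$ as a short linear combination
of values $Z_H(a,b)$. Here $Z_H(a,b)$ sums over all partial matchings, with edge
weights $H$ and with weights $a_i,b_j$ on unmatched rows and columns. The vectors
$a,b$ are complex, and they range over the removed singular spaces. They are
therefore orthogonal to $H$. We never approximate near a single saddle point,
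which is why no spectral gap is needed.

\paragraph*{Use orthogonality to center the remainder.}
We express $Z_H(a,b)$ as an expectation over independent bounded complex
variables $x_i$. Unless $a_i$ is small, row $i$ contributes a factor $a_i$, and
$x_i$ has mean $1/a_i$. The elementary inequality
\[
  |a_i|\le e^{(|a_i|^2-1)/2},
\]
applied to all rows and columns, produces $e^{-n}$. It remains to control the
means. By orthogonality, we may replace the mean $1/a_i$ by $1/a_i-\bar a_i$.
This vanishes on the unit circle, exactly where the displayed inequality is
tight. Away from the circle, the slack in the inequality pays for it. The
centered fluctuations cost only $\exp(O(\norm H_F^2))$.

\paragraph*{Replace sampling by compression.}
We reveal the variables $x_i$ one at a time and keep a short weighted list of
partial outcomes. The future acts on this list through an unknown vector of
controlled norm in a space of dimension $2^n$. Partial outcomes are product
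vectors in that space, so their inner products are easy to compute. A greedy rule
then shortens the list after each step, with small error against every such
future.

\subsection{Related work}

Barvinok computed permanents of rank $k$ exactly in time $n^{O(k)}$
\cite{Barvinok96}. \Cref{thm:complex} is an approximate version in which rank is
replaced by stable rank, and \cref{sec:low} uses the same low-rank expansion.
Gurvits gave a randomized algorithm with additive error $\eps\norm M^n$
\cite{Gurvits05}. Berkowitz and Devlin showed that $|\per(M)|/\norm M^n$ is
exponentially small unless $M$ resembles a permutation matrix \cite{BD}. For the
scaled adjacency matrix of a regular graph, \eqref{eq:inequality} follows from
Br\`egman's inequality \cite{Bregman}.

For entries in $[\theta,1]$, Barvinok gave a quasipolynomial-time scheme
\cite{Barvinok17}. Yi made it fully polynomial and allowed supports of density
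above $1/2$ \cite{Yi}. This is the closest earlier result. Yi's theorem also
covers hafnians, which we do not treat. Huber's randomized algorithm for dense
regular bipartite graphs \cite{Huber} has, like ours, a running time whose
exponent depends on the inverse density.

The compression lemma is the greedy form of Maurey's empirical method
\cite{Pisier}. Yin and Zhang recently used it to compress sums of products in
deterministic counting \cite{YZ}, and \cref{sec:evaluation} follows that idea.
Representing a complex weight by a probability measure on the complex plane is an
idea from lattice field theory \cite{Weingarten}. The new ingredients here are
the centering argument of \cref{sec:formula} and the bound it yields.

\paragraph*{Organization.}
\Cref{sec:prelim} collects the scaling and compression lemmas. \Cref{sec:low}
removes the large singular values. \Cref{sec:formula,sec:bound} represent and
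bound the remainder, and \cref{sec:evaluation} evaluates it.
\Cref{sec:completion} proves both theorems. Numerical precision is handled in
\cref{app:precision}.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.}
We write $\norm\cdot$ for the Euclidean norm of a vector and the operator norm of
a matrix, and $\norm\cdot_F$ for the Frobenius norm. The transpose $x^\top$ does
not conjugate. The submatrix of $H$ with rows $S$ and columns $T$ is $H[S,T]$,
and the empty matrix has permanent one. For $1\le r\le n$, put
\[
  \Gamma(r)=(en/r)^r,\qquad \Gamma(0)=1.
\]
The function $\Gamma$ is increasing. For $c\ge1$ and $r\ge1$,
\begin{equation}\label{eq:gamma}
  e^r\le\Gamma(r),
  \qquad
  \Gamma(k)\le\Gamma(r)^c\quad\text{whenever }k\le\min\{n,cr\}.
\end{equation}
Indeed, if $k>r$ then $(en/k)^k\le(en/r)^{cr}$.

\subsection{Matrix scaling}

We use two published results. Every doubly stochastic matrix has permanent at
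least $n!/n^n\ge e^{-n}$ \cite{Egorychev,Falikman}. Also, if $A\ge0$ and
$\per(A)>0$, then in time $\poly(B,1/\delta)$ one can rescale the rows and
columns of $A$ by positive rationals so that all row sums equal one and the
column sums are within $\delta$ of one in total \cite{LSW}.

\begin{lemma}[Scaling]\label{lem:scaling}
Given a rational $A\ge0$ with $\per(A)>0$, one can compute in polynomial time
positive diagonal matrices $D_1,D_2$ such that $M=D_1AD_2$ satisfies
\[
  \norm M\le1,\qquad \norm M_F^2\le4r(A),\qquad \per(M)\ge e^{-n}/2.
\]
\end{lemma}

\begin{proof}
Let $M_0$ be the scaling above with $\delta=1/(4n^2)$. If $|S|+|T|-n\ge1$, the
entries of $M_0[S,T]$ sum to at least
\[
  |S|+|T|-n-\delta\ge(1-\delta)(|S|+|T|-n).
\]
By the max-flow min-cut theorem, there is a doubly stochastic $X$ with
$(1-\delta)X\le M_0$ entrywise. Put $M=M_0/(1+\delta)$. Its row and column sums
are at most one, so $\norm M\le1$. Moreover,
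$\per(M)\ge(1-2\delta)^ne^{-n}\ge e^{-n}/2$.

Rescaling rows and columns changes the objective defining $P$ by a constant.
Hence
\[
  \sum_{i,j}P_{ij}\log\frac{P_{ij}}{(M_0)_{ij}}
  \le\sum_{i,j}X_{ij}\log\frac{X_{ij}}{(M_0)_{ij}}
  \le n\log\frac1{1-\delta}\le2n\delta.
\]
Pinsker's inequality for the probability vectors $P/n$ and $M_0/n$ gives
$\sum_{i,j}|P_{ij}-(M_0)_{ij}|\le2n\sqrt\delta=1$. Thus
$\norm M_F\le\norm P_F+1\le2\sqrt{r(A)}$.
\end{proof}

\subsection{Greedy compression}

\begin{lemma}[Compression]\label{lem:compression}
Let $z_1,\ldots,z_m$ be vectors of norm at most one in a Hilbert space, and let
$z=\sum_s\pi_sz_s$ for a probability vector $\pi$. Given $\pi$ and the inner
products of the $z_s$, one can find in time $\poly(m,N)$ indices
$s_1,\ldots,s_N$ with
\[
  \Bigl\lVert z-\frac1N\sum_{\ell=1}^Nz_{s_\ell}\Bigr\rVert\le\sqrt{2/N}.
\]
It suffices to know the data to accuracy $1/\poly(m,N)$.
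\end{lemma}

\begin{proof}
Put $R_0=0$ and $R_\ell=R_{\ell-1}+z_{s_\ell}-z$. Choose $s_\ell$ so that
$\norm{R_\ell}^2$ is within $1$ of its minimum. The $\pi$-average of
$\norm{R_{\ell-1}+z_s-z}^2$ is at most $\norm{R_{\ell-1}}^2+1$, because the cross
term vanishes. Therefore $\norm{R_N}^2\le2N$. Every squared norm that we compare
is a combination of the given inner products.
\end{proof}

\section{Removing the large singular values}\label{sec:low}

Suppose that
\begin{equation}\label{eq:svd}
  M=\sum_{\ell=1}^n\sigma_\ell\,p_\ell q_\ell^\top,
  \qquad 1\ge\sigma_1\ge\cdots\ge\sigma_n\ge0,
\end{equation}
where each of the families $(p_\ell)$ and $(q_\ell)$ consists of pairwise
orthogonal vectors of norm at most one. The singular value decomposition has this
form. Let $k$ be the number of indices with $\sigma_\ell>2^{-8}$, and put
$H=\sum_{\ell>k}\sigma_\ell p_\ell q_\ell^\top$. Then
\begin{equation}\label{eq:split}
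  \norm H\le2^{-8},\qquad
  \norm H_F^2\le\sum_\ell\sigma_\ell^2,\qquad
  k\le2^{16}\sum_\ell\sigma_\ell^2.
\end{equation}
For $a,b\in\C^n$, define
\[
  Z_H(a,b)=\sum_{\substack{S,T\subseteq[n]\\|S|=|T|}}
  \per(H[S,T])\prod_{i\notin S}a_i\prod_{j\notin T}b_j.
\]
Call $(a,b)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
  H^\top\bar a=0\qquad\text{and}\qquad H\bar b=0.
\end{equation}

\begin{lemma}[Low-rank expansion]\label{lem:expansion}
There is an explicit list of at most $\Gamma(k)^{O(1)}\poly(n)$ triples
$(c_s,a_s,b_s)$, with $c_s\in\C$ and each $(a_s,b_s)$ admissible, such that
$\norm{a_s}^2,\norm{b_s}^2\le2n$ and
\[
  \per(M)=\sum_sc_sZ_H(a_s,b_s),
  \qquad
  \sum_s|c_s|\,e^{(\norm{a_s}^2+\norm{b_s}^2)/2}\le\Gamma(k)^4.
\]
\end{lemma}

\begin{proof}
If $k=0$, take the single triple $(1,0,0)$. Assume $k\ge1$.

\medskip\noindent\emph{A sum of coefficients.}
Let $U$ and $V$ be the $n\times k$ matrices with columns $\sigma_\ell p_\ell$ and
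$q_\ell$ for $\ell\le k$. Then $M=H+UV^\top$ and $\norm U,\norm V\le1$. By
orthogonality, $(Uw,Vw')$ is admissible for all $w,w'\in\C^k$. Expanding the
permanent of a sum gives
\[
  \per(M)=\sum_{|S|=|T|}\per(H[S,T])\per\bigl((UV^\top)[S^c,T^c]\bigr).
\]
By the product rule, the last permanent is the result of applying
$\prod_{i\notin S}\sum_\ell U_{i\ell}\,\partial/\partial w_\ell$ to the
polynomial $\prod_{j\notin T}(Vw)_j$. For multi-indices of equal total degree,
$\partial^\alpha w^\beta$ equals $\alpha!$ if $\alpha=\beta$ and zero otherwise.
Hence
\begin{equation}\label{eq:coefficients}
  \per(M)=\sum_{\alpha\in\cA}\alpha!\,[w^\alpha w'^\alpha]\,G(w,w'),
  \qquad G(w,w')=Z_H(Uw,Vw'),
\end{equation}
where $\cA=\{\alpha\in\Z_{\ge0}^k:\sum_\ell\alpha_\ell\le n\}$. Every monomial of
$G$ has its exponents in $\cA\times\cA$, and
\[
  |\cA|=\binom{n+k}k\le(2en/k)^k\le\Gamma(k)^2.
\]

\medskip\noindent\emph{Extracting one coefficient.}
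The integers $\sum_\ell\alpha_\ell(n+1)^{\ell-1}$, $\alpha\in\cA$, are distinct.
The product of their pairwise absolute differences is less than
$(n+1)^{k|\cA|^2}$. Since $\operatorname{lcm}(1,\ldots,\nu)\ge2^{\nu-1}$, some
integer $\nu\le2+k|\cA|^2\log_2(n+1)$ divides none of these differences. Find it
by search. For $\alpha\in\cA$ and $0\le s<\nu$, define $w^{(s)}\in\C^k$ by
\[
  w^{(s)}_\ell=\rho_\ell\exp\bigl(2\pi\mathrm i\,s(n+1)^{\ell-1}/\nu\bigr),
  \qquad \rho_\ell=\sqrt{\max\{\alpha_\ell,1\}}.
\]
Orthogonality of characters gives
\[
  [w^\alpha w'^\alpha]\,G
  =\frac1{\nu^2}\sum_{s,s'}
   \frac{G(w^{(s)},w^{(s')})}{(w^{(s)})^\alpha(w^{(s')})^\alpha}.
\]
Substituting this into \eqref{eq:coefficients} produces the list. It has
$|\cA|\nu^2$ members.

\medskip\noindent\emph{The total weight.}
All vectors attached to $\alpha$ have squared norm at most
$\sum_\ell\rho_\ell^2\le n+k\le2n$. Use $j!\le e\sqrt j\,(j/e)^j$ for $j\ge1$ and
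then the arithmetic--geometric mean inequality. The triples attached to $\alpha$
contribute at most
\[
  \prod_{\ell=1}^k\frac{\alpha_\ell!\,e^{\rho_\ell^2}}{\rho_\ell^{2\alpha_\ell}}
  \le\prod_{\ell=1}^ke\rho_\ell
  \le e^k\Bigl(\frac{n+k}k\Bigr)^{k/2}\le\Gamma(k)^2
\]
to the weighted sum. Now sum over $\cA$.
\end{proof}

\section{A centered formula for the remainder}\label{sec:formula}

In this section and the next two, fix a matrix $H$ with $\norm H\le2^{-8}$ and an
admissible pair $(a,b)$. For $z\in\C$, define
\[
  (\lambda(z),\mu(z))=
  \begin{cases}
    (z,\ 1/z),&|z|\ge1/4,\\
    (3/8,\ 0),&|z|<1/4,
  \end{cases}
  \qquad m(z)=\mu(z)-\bar z.
\]
We apply $\mu$ and $m$ to vectors coordinatewise. The following inequality is the
source of the factor $e^{-n}$.

\begin{lemma}[One-vertex inequality]\label{lem:vertex}
For every $z\in\C$,
\[
  |\lambda(z)|\,e^{|m(z)|^2/64}\le e^{(|z|^2-1)/2}.
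\]
\end{lemma}

\begin{proof}
If $|z|<1/4$, the left side is at most $\frac38e^{1/1024}<e^{-1/2}$. Otherwise put
$y=|z|^2\ge1/16$, so that $|m(z)|^2=(y-1)^2/y$. Then
\[
  y-1-\log y=\int_1^y\frac{t-1}t\,dt
  \ge\frac{(y-1)^2}{2\max\{1,y\}}\ge\frac{(y-1)^2}{32y}.
\]
Divide by two and exponentiate.
\end{proof}

\subsection{Rows as random variables}

\begin{lemma}[Row representation]\label{lem:row}
For each $z\in\C$ there is a random variable $x$ taking at most $n+2$ values, and
a function $\omega$ of $x$, such that $|x|=8$, $|\omega|\le1$, $\E x=\mu(z)$, and
\[
  z f(0)+f'(0)=\lambda(z)\,\E[\omega f(x)]
\]
for every polynomial $f$ of degree at most $n$.
\end{lemma}

\begin{proof}
The possible values of $x$ are $8$ times the $(n+2)$nd roots of unity.

If $|z|\ge1/4$, put $\omega=1$ and give the value $x$ probability
\[
  \frac1{n+2}\Bigl(1+2\Re\frac1{zx}\Bigr).
\]
This is nonnegative because $|zx|\ge2$. Summing over the roots of unity shows
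that the total mass is one, that $\E x=1/z$, and that $\E x^j=0$ for
$2\le j\le n$.

If $|z|<1/4$, let $x$ be uniform and put $\omega=\frac83(z+1/x)$. Then
$|\omega|\le1$ and $\E x=0$. For $0\le j\le n$, the expectation of $(z+1/x)x^j$ is
$z$ when $j=0$, one when $j=1$, and zero otherwise.
\end{proof}

Let $(x_i,\omega_i)$ be independent pairs given by \cref{lem:row} with $z=a_i$.
Directly from the definition of $Z_H$,
\[
  Z_H(a,b)=\prod_i\Bigl(a_i+\frac{\partial}{\partial y_i}\Bigr)
  \prod_j\bigl(b_j+(H^\top y)_j\bigr)\Big|_{y=0}.
\]
We may therefore apply \cref{lem:row} to each $y_i$ in turn. Write $h_i$ for the
$i$th row of $H$, viewed as a column vector, and set
\[
  \xi_i=x_i-\mu(a_i),\qquad
  v_t=\sum_{i\le t}\xi_ih_i,\qquad
  u=H^\top m(a).
\]
Each $\xi_i$ has mean zero. Since $H^\top\bar a=0$, we have $H^\top x=v_n+u$. This
is the first use of admissibility. We obtain
\begin{equation}\label{eq:expectation}
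  Z_H(a,b)=\prod_i\lambda(a_i)\cdot
  \E\Bigl[\omega_1\cdots\omega_n\prod_j\bigl(b_j+(v_n+u)_j\bigr)\Bigr].
\end{equation}

\subsection{Columns as a bilinear form}

Next we separate the past from the future in the product over columns.

\begin{lemma}[Column factorization]\label{lem:column}
There are a map $\Phi:\C^n\to(\C^2)^{\otimes n}$ with explicit product vectors as
values, and a matrix $J$ with $\norm J\le1$, such that for all $v,v'\in\C^n$,
\begin{equation}\label{eq:column}
  \prod_j(b_j+v_j+v_j')
  =e^{\norm{m(b)}^2/64}\prod_j\lambda(b_j)\cdot\Phi(v)^\top J\,\Phi(v').
\end{equation}
Moreover,
\begin{equation}\label{eq:feature}
  \norm{\Phi(v)}\le e^{64\norm v^2}\qquad\text{for all }v\in\range(H^\top).
\end{equation}
\end{lemma}

\begin{proof}
For $z\in\C$, define
\[
\begin{aligned}
  \phi_j(z)&=\begin{pmatrix}1+z/b_j\\ z/b_j\end{pmatrix},&
  J_j&=\begin{pmatrix}1&0\\0&-1\end{pmatrix}&&\text{if }|b_j|\ge1/4,\\
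  \phi_j(z)&=\begin{pmatrix}1\\ 8z\end{pmatrix},&
  J_j&=\frac83\begin{pmatrix}b_j&1/8\\1/8&0\end{pmatrix}&&\text{if }|b_j|<1/4.
\end{aligned}
\]
In both cases $\norm{J_j}\le1$, and
\[
  \lambda(b_j)\,\phi_j(z)^\top J_j\phi_j(z')=b_j+z+z',
  \qquad
  \norm{\phi_j(z)}^2\le1+2\Re(\mu(b_j)z)+64|z|^2.
\]
Put $J=\bigotimes_jJ_j$ and
$\Phi(v)=e^{-\norm{m(b)}^2/128}\bigotimes_j\phi_j(v_j)$. This gives
\eqref{eq:column}.

If $v\in\range(H^\top)$, then $H\bar b=0$ implies $\bar b^\top v=0$. This is the
second use of admissibility. It gives $\mu(b)^\top v=m(b)^\top v$, and therefore
\[
  \sum_j\log\norm{\phi_j(v_j)}
  \le\Re\bigl(m(b)^\top v\bigr)+32\norm v^2
  \le\frac{\norm{m(b)}^2}{128}+64\norm v^2.
  \qedhere
\]
\end{proof}

Define a scalar $\Lambda$ and, for $0\le t\le n$, a vector $\Psi_t$ by
\begin{align*}
  \Lambda&=e^{(\norm{m(a)}^2+\norm{m(b)}^2)/64}
           \prod_i\lambda(a_i)\prod_j\lambda(b_j),\\
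  \Psi_t&=e^{-\norm{m(a)}^2/64}\,J\;
          \E\bigl[\omega_{t+1}\cdots\omega_n\,\Phi(v_n-v_t+u)\bigr].
\end{align*}
The vector $\Psi_t$ summarizes the rows after $t$. By \cref{lem:vertex},
\begin{equation}\label{eq:Lambda}
  0<|\Lambda|\le e^{(\norm a^2+\norm b^2)/2-n}.
\end{equation}
By \eqref{eq:column}, for every $v$,
\begin{equation}\label{eq:future}
  \Lambda\,\Phi(v)^\top\Psi_t=\prod_i\lambda(a_i)\cdot
  \E\Bigl[\omega_{t+1}\cdots\omega_n
    \prod_j\bigl(b_j+(v+v_n-v_t+u)_j\bigr)\Bigr].
\end{equation}
Comparing with \eqref{eq:expectation}, and conditioning on $x_t$, we get
\begin{equation}\label{eq:step}
  Z_H(a,b)=\Lambda\,\Phi(0)^\top\Psi_0,
  \qquad
  \Phi(v)^\top\Psi_{t-1}
  =\E\bigl[\omega_t\Phi(v+\xi_th_t)\bigr]^\top\Psi_t.
\end{equation}

\section{Bounding the remainder}\label{sec:bound}

It remains to control the centered sums $v_t$. We use a potential that can be
computed explicitly, because the algorithm will need it as well. Let $g\in\C^n$
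be Gaussian, with density proportional to $e^{-\norm g^2/512}$. Then
$\E\,e^{\Re(g^\top v)}=e^{128\norm v^2}$. Define
\[
  W_t(v)=\E_g\exp\Bigl(\Re(g^\top v)+32\sum_{i>t}|g^\top h_i|^2\Bigr).
\]
Put $S_t=\sum_{i>t}\bar h_ih_i^\top$. This matrix is positive semidefinite, and
$S_t\preceq H^*H\preceq2^{-16}I$. So the Gaussian integral converges, and
\begin{equation}\label{eq:W}
  W_t(v)=\det(I-2^{14}S_t)^{-1}
  \exp\bigl(128\,v^\top(I-2^{14}S_t)^{-1}\bar v\bigr).
\end{equation}
Fix a number $K\ge\exp(2^{15}\norm H_F^2)$.

\begin{lemma}[Potential]\label{lem:potential}
For all $v\in\range(H^\top)$ and all relevant $t$,
\[
  \norm{\Phi(v)}\le W_t(v),\qquad
  \E\,W_t(v+\xi_th_t)\le W_{t-1}(v),\qquad
  W_t(0)\le K,\qquad
  \norm{\Psi_t}\le K.
\]
\end{lemma}

\begin{proof}
We have $W_t(v)\ge W_n(v)=e^{128\norm v^2}$, so the first claim follows from
\eqref{eq:feature}.

For $z\in\C$, the variable $\Re(z\xi_t)$ has mean zero and lies in an interval of
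length $16|z|$. Hoeffding's lemma gives $\E\,e^{\Re(z\xi_t)}\le e^{32|z|^2}$.
Apply this with $z=g^\top h_t$ inside the definition of $W_t$. This proves the
second claim.

The eigenvalues of $2^{14}S_t$ lie in $[0,1/4]$, where $(1-y)^{-1}\le e^{2y}$.
Their sum is at most $2^{14}\norm H_F^2$. The third claim now follows from
\eqref{eq:W}.

Finally, $v_n-v_t+u$ lies in $\range(H^\top)$, and
$128\norm u^2\le2^{-9}\norm{m(a)}^2$. By \eqref{eq:feature},
\[
  \norm{\Psi_t}
  \le e^{-\norm{m(a)}^2/64}\,\E\,e^{128\norm{v_n-v_t}^2+128\norm u^2}
  \le\E\,W_n(v_n-v_t).
\]
Applying the second claim repeatedly bounds the right side by $W_t(0)\le K$.
\end{proof}

\begin{proposition}[Remainder bound]\label{prop:bound}
If $\norm H\le2^{-8}$ and $(a,b)$ is admissible, then
\[
  |Z_H(a,b)|\le
  \exp\Bigl(-n+\frac{\norm a^2+\norm b^2}2+2^{15}\norm H_F^2\Bigr).
\]
\end{proposition}

\begin{proof}
Combine \eqref{eq:step} and \eqref{eq:Lambda} with $\norm{\Phi(0)}\le1$ and
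$\norm{\Psi_0}\le K$, taking $K=\exp(2^{15}\norm H_F^2)$.
\end{proof}

\section{Evaluating the remainder}\label{sec:evaluation}

\begin{proposition}[Deterministic evaluation]\label{prop:evaluation}
Suppose $\norm H\le2^{-8}$ and $(a,b)$ is admissible. Let
$K\ge\exp(2^{15}\norm H_F^2)$ be an integer and let $0<\delta\le1$. A
deterministic algorithm computes $\widehat Z$ with
\[
  |\widehat Z-Z_H(a,b)|\le\delta\,e^{(\norm a^2+\norm b^2)/2-n}
\]
using $\poly(n,K,1/\delta)$ operations.
\end{proposition}

\begin{proof}
A \emph{particle} at time $t$ consists of a weight $c\ge0$ and an outcome of
$(x_1,\ldots,x_t)$. The outcome determines $\omega=\omega_1\cdots\omega_t$ and
$v=v_t\in\range(H^\top)$. For a list $\cL$ of particles at time $t$, put
\[
  Y(\cL)=\sum_{\cL}c\,\omega\,\Phi(v),
  \qquad
  \operatorname{mass}(\cL)=\sum_{\cL}c\,W_t(v).
\]
Let $N=\lceil16n^2K^4/\delta^2\rceil$ and $K_t=(1+1/n)^tK\le eK$. We construct
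lists $\cL_t$ with at most $N$ particles and mass at most $K_t$. The list $\cL_0$
has one particle, of weight one. Its mass is $W_0(0)\le K_0$.

\medskip\noindent\emph{Branching.}
Given $\cL_{t-1}$, extend each particle by every value of $x_t$, multiplying its
weight by the probability of that value. The resulting list $\cL_t'$ has at most
$(n+2)N$ particles. By \eqref{eq:step} and \cref{lem:potential},
\begin{equation}\label{eq:branch}
  Y(\cL_t')^\top\Psi_t=Y(\cL_{t-1})^\top\Psi_{t-1},
  \qquad
  \operatorname{mass}(\cL_t')\le K_{t-1}.
\end{equation}

\medskip\noindent\emph{Compression.}
Index the particles of $\cL_t'$ by $s$, and write $c^s,\omega^s,v^s$ for their
data. Using \eqref{eq:W}, compute rational numbers $\widehat W^s$ between
$W_t(v^s)$ and $(1+1/n)W_t(v^s)$. Put
\[
  \pi_s=\frac{c^s\,\widehat W^s}{K_t},
  \qquad
  z_s=\frac{\omega^s\,\Phi(v^s)}{\widehat W^s}.
\]
By \eqref{eq:branch} we have $\sum_s\pi_s\le1$. Assign the leftover probability to
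the zero vector. By \cref{lem:potential} we have $\norm{z_s}\le1$, and by
construction $Y(\cL_t')=K_t\sum_s\pi_sz_s$.

The $z_s$ are product vectors, so each inner product takes $O(n)$ operations.
Apply \cref{lem:compression}. For each selected particle $s$, counted with
multiplicity, put its outcome into $\cL_t$ with weight $K_t/(N\widehat W^s)$.
Discard selections of the zero vector. Then $\cL_t$ has at most $N$ particles, its
mass is at most $K_t$, and
\begin{equation}\label{eq:compress}
  \norm{Y(\cL_t)-Y(\cL_t')}\le eK\sqrt{2/N}.
\end{equation}

\medskip\noindent\emph{The output.}
Return $\widehat Z=\Lambda\,Y(\cL_n)^\top\Psi_n$. By \eqref{eq:future} with $t=n$,
this is the explicit sum
\[
  \widehat Z=\prod_i\lambda(a_i)\cdot
  \sum_{\cL_n}c\,\omega\prod_j(b_j+v_j+u_j).
\]
In particular, the vectors $\Psi_t$ are never computed. By \eqref{eq:step} and
\eqref{eq:branch}, the error telescopes:
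\[
  \widehat Z-Z_H(a,b)
  =\Lambda\sum_{t=1}^n\bigl(Y(\cL_t)-Y(\cL_t')\bigr)^\top\Psi_t.
\]
By \eqref{eq:compress} and $\norm{\Psi_t}\le K$, its absolute value is at most
$|\Lambda|\,neK^2\sqrt{2/N}\le\delta|\Lambda|$. Now use \eqref{eq:Lambda}.
\end{proof}

\section{Completing the approximation scheme}\label{sec:completion}

\begin{proof}[Proof of \cref{thm:complex}]
Take the singular value decomposition of $M$ in \eqref{eq:svd}. By
\eqref{eq:split}, $\norm H_F^2\le r$ and $k\le\min\{n,2^{16}r\}$. Combining
\cref{lem:expansion,prop:bound} with \eqref{eq:gamma} gives
\[
  |\per(M)|\le e^{-n}\,e^{2^{15}r}\,\Gamma(k)^4\le e^{-n}\,\Gamma(r)^{2^{19}}.
\]
This is \eqref{eq:inequality}.

For the algorithm, form the list of \cref{lem:expansion}. Evaluate each
$Z_H(a_s,b_s)$ by \cref{prop:evaluation}, with $K=e^{O(r)}$ and with a rational
$\delta$ between $\eps/(8\Gamma(k)^4)$ and $\eps/(4\Gamma(k)^4)$. Return
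$\sum_sc_s\widehat Z_s$. The error is at most
\[
  \delta e^{-n}\sum_s|c_s|\,e^{(\norm{a_s}^2+\norm{b_s}^2)/2}\le\eps e^{-n}/4.
\]
By \eqref{eq:gamma}, the length of the list, $K$, and $1/\delta$ are all at most
$\Gamma(r)^{O(1)}\poly(n,1/\eps)$. \Cref{app:precision} implements these steps in
binary arithmetic within the remaining error budget.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Compute $M=D_1AD_2$ by \cref{lem:scaling}. Apply \cref{thm:complex} to $M$ with
additive error $\eps e^{-n}/6$, and let $T$ be the real part of the answer. Since
$\per(M)\ge e^{-n}/2$,
\[
  (1-\eps/3)\per(M)\le T\le(1+\eps/3)\per(M).
\]
Return
\[
  L=\frac{T}{(1+\eps/3)\det(D_1)\det(D_2)}.
\]
The guarantee follows from $(1+\eps/3)/(1-\eps/3)\le1+\eps$. Finally,
$\norm M_F^2\le\min\{n,4r(A)\}$, so \eqref{eq:gamma} gives the stated running
time.
\end{proof}

\appendix

\section{Finite-precision computation}\label{app:precision}

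The argument uses exact orthogonality in \eqref{eq:admissible}. We preserve it by
rounding the matrix first and then working with exact admissible pairs. Below,
``rational'' means Gaussian rational, and $\kappa$ is a precision parameter. A
sufficiently large value $\kappa=\poly(B,\log(2/\eps))$ will do.

\paragraph*{The decomposition.}
An approximate singular value decomposition with error $2^{-\kappa}$, whose
factors are unitary up to the same error, can be computed in time
$\poly(B,\kappa)$ \cite{PanChen}. Apply rational Gram--Schmidt orthogonalization,
without normalization, to each family of singular vectors. Then multiply all the
vectors by a rational number slightly below one, and clip the singular values to
$[0,1]$. This gives a rational matrix $M'$ that has exactly the form
\eqref{eq:svd}, with $\norm{M-M'}\le2^{-\kappa+O(n)}$ and
$\sum_\ell\sigma_\ell^2\le2r$. All entries of $M$ and $M'$ have modulus at most
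one, so
\[
  |\per(M)-\per(M')|\le n\cdot n!\,\norm{M-M'}\le\eps e^{-n}/4.
\]
We run the algorithm on $M'$. Replacing $r$ by $2r$ in \eqref{eq:split} changes
only the implied constants.

\paragraph*{The evaluation points.}
In \cref{lem:expansion}, round the real and imaginary parts of each $w^{(s)}$
toward zero, to $\kappa$ bits. The pairs $(Uw,Vw')$ are now rational and still
exactly admissible. The bounds on their norms remain valid. Round the
coefficients $c_s$ in the same way. The number of terms, the coefficients, and
the values and derivatives of $Z_H$ on the region $\norm a^2,\norm b^2\le2n$ are
all at most $\exp(\poly(n))$. So these roundings change the sum by at most
$\eps e^{-n}/4$.

\paragraph*{The particles.}
For rational $a,b$, the tests $|a_i|\ge1/4$ and $|b_j|\ge1/4$ are exact. Store
each outcome as a sequence of indices of roots of unity. The weights in $\cL_t$
are the rational numbers $K_t/(N\widehat W^s)$. They are recomputed at every step,
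so their bit lengths do not accumulate.

Every other quantity in \cref{prop:evaluation} is an explicit expression in
rational data, roots of unity, and exponentials. All intermediate values have
modulus at most $\exp(\poly(n))$. The denominators in \eqref{eq:W} are bounded
away from zero by $\exp(-O(n))$, and $W_t\ge1$. Each quantity can therefore be
evaluated to $\kappa$ bits in time polynomial in $\kappa$, the input length, and
the list size \cite{Brent}. This suffices for $\widehat W^s$ and for
\cref{lem:compression}, whose proof allows approximate comparisons. The
inequalities in the analysis concern the exact vectors indexed by the stored
outcomes, so they are unaffected. Evaluating the final sums costs at most another
$\eps e^{-n}/4$. The four errors add up to at most $\eps e^{-n}$.

{\small
\begin{thebibliography}{99}

\bibitem{Anari}
N.~Anari. Beyond the Bethe approximation of the permanent. arXiv:2608.28031, 2026.

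\bibitem{AR}
N.~Anari and A.~Rezaei. A tight analysis of Bethe approximation for permanent.
\emph{SIAM J. Comput.} 54(4), 2025.

\bibitem{Barvinok96}
A.~Barvinok. Two algorithmic results for the traveling salesman problem.
\emph{Math. Oper. Res.} 21(1):65--84, 1996.

\bibitem{Barvinok17}
A.~Barvinok. Approximating permanents and hafnians. \emph{Discrete Analysis}
2017:2.

\bibitem{BD}
R.~Berkowitz and P.~Devlin. A stability result using the matrix norm to bound the
permanent. \emph{Israel J. Math.} 224:437--454, 2018.

\bibitem{Bregman}
L.~M. Br\`egman. Some properties of nonnegative matrices and their permanents.
\emph{Soviet Math. Dokl.} 14:945--949, 1973.

\bibitem{Brent}
R.~P. Brent. Fast multiple-precision evaluation of elementary functions.
\emph{J. ACM} 23(2):242--251, 1976.

\bibitem{DJ}
D.~Dong and V.~Jain. A deterministic $(1+\varepsilon)^n$ approximation for the
permanent of a nonnegative matrix. arXiv:2609.11049, 2026.

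\bibitem{Egorychev}
G.~P. Egorychev. The solution of van der Waerden's problem for permanents.
\emph{Adv. Math.} 42:299--305, 1981.

\bibitem{Falikman}
D.~I. Falikman. Proof of the van der Waerden conjecture regarding the permanent
of a doubly stochastic matrix. \emph{Math. Notes} 29:475--479, 1981.

\bibitem{Gurvits05}
L.~Gurvits. On the complexity of mixed discriminants and related problems. In
\emph{MFCS}, 2005.

\bibitem{Huber}
M.~Huber. Exact sampling from perfect matchings of dense regular bipartite
graphs. \emph{Algorithmica} 44:183--193, 2006.

\bibitem{JSV}
M.~Jerrum, A.~Sinclair, and E.~Vigoda. A polynomial-time approximation algorithm
for the permanent of a matrix with nonnegative entries. \emph{J. ACM}
51(4):671--697, 2004.

\bibitem{KLM}
S.~Kudria, J.~Luo, and M.~Majid. Subexponential approximation of the permanent in
deterministic polynomial time. arXiv:2609.10516, 2026.

\bibitem{LSW}
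N.~Linial, A.~Samorodnitsky, and A.~Wigderson. A deterministic strongly polynomial
algorithm for matrix scaling and approximate permanents. \emph{Combinatorica}
20(4):545--568, 2000.

\bibitem{NP}
I.~Narang and W.~Perkins. Structural corrections to the Bethe approximation of the
permanent. arXiv:2608.31061, 2026.

\bibitem{PanChen}
V.~Y. Pan and Z.~Q. Chen. The complexity of the matrix eigenproblem. In
\emph{STOC}, 1999.

\bibitem{Pisier}
G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, 1980--1981.

\bibitem{Valiant}
L.~G. Valiant. The complexity of computing the permanent. \emph{Theoret. Comput.
Sci.} 8(2):189--201, 1979.

\bibitem{Weingarten}
D.~Weingarten. Complex probabilities on $\mathbb R^N$ as real probabilities on
$\mathbb C^N$ and an application to path integrals. \emph{Phys. Rev. Lett.}
89:240201, 2002.

\bibitem{Yi}
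Z.~Yi. Diffuse Gaussian truncation for deterministic approximate counting.
arXiv:2609.04079, 2026.

\bibitem{YZ}
Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree.
arXiv:2611.41741, 2026.

\end{thebibliography}
}

\end{document}
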